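\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{mathtools,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ECE}{\mathsf{ECE}}
\newcommand{\CalDist}{\mathsf{CalDist}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\Reg}{\mathsf{Reg}}
\newcommand{\Bias}{\mathsf{Bias}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}[1]{\mathbf{1}[#1]}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\title{Halving the Exponent of Sequential Multiclass Calibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
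\maketitle

\begin{abstract}
The classical way to make calibrated forecasts on an adversarial sequence with $K$ possible outcomes is to discretize the simplex. This reaches an average $\ell_1$ calibration error of $\eps$ after $O_K(\eps^{-(K+1)})$ rounds. We prove that $O_K(\eps^{-K/2-O(K/\log K)})$ rounds suffice, an essentially quadratic improvement for large $K$. Our forecaster also \emph{recalibrates}: its average Brier loss exceeds that of an arbitrary stream of external predictions by at most $\eps$.

For recalibration, the leading term $K/2$ is optimal, even when the calibration error is replaced by the smaller \emph{distance from calibration}. For the latter measure, we determine the minimax number of rounds to be $\Theta_K(\eps^{-(K+1)/2})$ for every $K\ge4$.

The main ingredient is a new jump inequality: a bounded submartingale of convex functions in $n$ dimensions makes $O_n(\eps^{-n/2-O(n/\log n)})$ jumps of size $\eps$ in the uniform norm, in expectation.
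\end{abstract}

\section{Introduction}
A forecaster is \emph{calibrated} if, on the rounds where it announces a distribution $q$, the outcomes have empirical distribution close to $q$~\cite{Daw82}. Foster and Vohra~\cite{FV98} discovered that a randomized forecaster can be calibrated even against an adversary. With $K$ possible outcomes, the standard bound on the number of rounds needed for an average error of $\eps$ is $O_K(\eps^{-(K+1)})$; see, e.g.,~\cite{MS10}.

The exponent has a simple explanation. Rounding forecasts with error $\eps$ requires $\eps^{-(K-1)}$ different values, and each value must be used $\eps^{-2}$ times before the noise averages out. This trade-off is the basis of Hart's minimax proof of calibration~\cite{Har25}. It also appears in the recent work of Qiao~\cite{Qia26} on the distance from calibration, where it gives a tight $\Theta(\eps^{-3})$ sample size for one-sided estimation with binary labels. For the stronger goal of online multicalibration, it is known to be tight up to logarithmic factors~\cite{CLNR26,HMRZ26}.

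For calibration itself, Dagan, Daskalakis, Fishelson, Golowich, Kleinberg, and Okoroafor~\cite{DDF25} showed that the exponent can be lowered by a small constant when $K=2$. Their argument uses the ordering of the line. To our knowledge, no improvement on the exponent $K+1$ has appeared for any $K\ge3$. This leaves a basic question:
\begin{quote}
\centering\emph{Must a calibrated forecaster pay for an $\eps$-net of the simplex?}
\end{quote}
We show that roughly the square root of this price is enough. This remains true if the forecaster must preserve the accuracy of a given predictor, and in that case the square root is optimal.

\subsection{Problem Setup}
Let $\Delta\subset\R^K$ be the probability simplex, with vertices $e_1,\dots,e_K$. We write $|\cdot|$ for the Euclidean norm. In each round $t\in[T]$, the adversary picks a \emph{hint} $h_t\in\Delta$ and an outcome $y_t\in\{e_1,\dots,e_K\}$. The forecaster sees $h_t$ and picks a forecast $q_t\in\Delta$, after which $q_t$ and $y_t$ are revealed. Both players may randomize and use the entire past.

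\paragraph{Calibration measures.} The $\ell_1$ calibration error and the distance from calibration~\cite{BGHN23,QZ24} are
\[
\ECE(q)\coloneqq\sum_{z\in\Delta}\Big\|\sum_{t:\,q_t=z}(y_t-z)\Big\|_1
\quad\text{and}\quad
\CalDist(q)\coloneqq\min_{q':\,\ECE(q')=0}\ \sum_{t=1}^T\|q_t-q'_t\|_1 .
\]
Replacing each forecast value by the average outcome on its rounds shows that $\CalDist\le\ECE$.

\paragraph{Recalibration.} The hints model an existing predictor whose accuracy we wish to keep~\cite{KE17,OKS24,HTY26}. The regret in Brier loss is $\Reg\coloneqq\sum_t(|y_t-q_t|^2-|y_t-h_t|^2)$. For $\Err\in\{\ECE,\CalDist\}$, let
\[
V^{\Err}_K(T)\coloneqq\inf_{\text{forecaster}}\ \sup_{\text{adversary}}\ \E\big[\Err+\max\{\Reg,0\}\big].
\]
An upper bound on this quantity applies in particular to ordinary calibration, where there are no hints. A subscript in $O_K(\cdot)$ or $O_n(\cdot)$ allows the hidden constant to depend on that parameter. Constants without a subscript are absolute.

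\subsection{Overview of Results}
Our main result lowers the exponent from $K+1$ to $(1/2+o(1))K$.

\begin{theorem}\label{thm:main}
For every $K\ge2$, we have $V^{\ECE}_K(T)=O_K(T^{1-1/\gamma_K})$, where $\gamma_K=K/2+O(K/\log K)$.
\end{theorem}

The constant in the $O(K/\log K)$ term is large, so Theorem~\ref{thm:main} improves on the classical bound once $K$ exceeds an absolute constant. Our second result concerns the distance from calibration and is sharp for small $K$ as well.

\begin{theorem}\label{thm:dist}
For every $K\ge2$, we have $V^{\CalDist}_K(T)=\Omega_K(T^{1-2/(K+1)})$. Conversely, $V^{\CalDist}_K(T)=O_K(T^{1-2/(K+1)})$ for every $K\ge4$, and $V^{\CalDist}_3(T)=O(\sqrt T\log T)$.
\end{theorem}

Since $\CalDist\le\ECE$, the two theorems determine the leading exponent for both measures.

\begin{corollary}
For either measure, the least $T$ with $V^{\Err}_K(T)\le\eps T$ is at least $\Omega_K(\eps^{-(K+1)/2})$ and at most $O_K(\eps^{-K/2-O(K/\log K)})$.
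\end{corollary}

We derive Theorem~\ref{thm:main} from a statement about random convex functions. Write $\|u\|_B\coloneqq\max_{x\in B}|u(x)|$. A convex body is \emph{symmetric} if it is symmetric about the origin.

\begin{definition}[Convex submartingales and jumps]
A \emph{convex submartingale} on a convex body $D\subset\R^n$ is an adapted sequence $u_0,\dots,u_T$ of continuous convex functions on $D$, over a finite filtered probability space, such that $\E[u_{t+1}(x)\mid\F_t]\ge u_t(x)$ for every $x\in D$.

For $B\subseteq D$, let $N_\eps(u;B)$ be the largest $m$ for which there are times $s_1<t_1\le s_2<t_2\le\dots\le s_m<t_m$ with $\|u_{t_i}-u_{s_i}\|_B\ge\eps$ for all $i$. For a real sequence, $N_\eps$ is defined in the same way using absolute values.

Let $J_n(\eps)$ be the supremum of $\E N_\eps(u;B)$ over all symmetric convex bodies $B\subset\R^n$ and all $[-1,1]$-valued convex submartingales on $4B$, of any length.
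\end{definition}

\begin{theorem}[Jump inequality]\label{thm:jump}
For every $n\ge2$ and $\eps\in(0,1]$, we have $J_n(\eps)=O_n(\eps^{-\alpha_n})$, where $\alpha_n=n/2+O(n/\log n)$.
\end{theorem}

The term $n/2$ cannot be improved. Take the tangent planes of $|x|^2$ at the points of a $\sqrt\eps$-grid, and let $u_t$ be the maximum of the first $t$ of them. This deterministic process makes $\Omega_n(\eps^{-n/2})$ jumps of size $\eps$.

\subsection{Related Work}
\paragraph{Sequential calibration.} For $K=2$, Qiao and Valiant~\cite{QV21} studied how a forecaster can cover up earlier errors, and proved the first lower bound on the ECE above $\sqrt T$. Dagan et al.~\cite{DDF25} improved this bound, and also used such cover-ups to beat $T^{2/3}$. Their upper bound was later made efficient~\cite{Zha26} and explicit~\cite{DF26}. Our forecaster likewise cancels old errors with later rounds, but its analysis does not use their sign-preservation game.

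For many outcomes, Peng~\cite{Pen25}, Fishelson, Golowich, Mohri, and Schneider~\cite{FGMS25}, and Fishelson and Mohri~\cite{FM26} address the opposite regime, in which $\eps$ is fixed and $K$ grows. Huang, Morgenstern, Roth, and Zhang~\cite{HMRZ26} obtain better rates when the outcome means lie in a low-dimensional affine subspace. Their worst-case exponent is the classical one.

\paragraph{Distance from calibration and recalibration.} The calibration distance is due to B\l{}asiok, Gopalan, Hu, and Nakkiran~\cite{BGHN23}, and its computation and estimation are studied in~\cite{Qia26}. Its minimax rate for binary sequences is $\Theta(\sqrt T)$~\cite{QZ24,ACRS25,JG26}. Hu, Tian, and Yang~\cite{HTY26} showed that binary recalibration with average ECE $\eps$ and average regret $\eps^2$ takes $\Theta(\eps^{-3})$ rounds.

Theorem~\ref{thm:dist} builds on several existing ideas. The hard instance is a multiclass version of those in~\cite{CLNR26,HTY26}. The upper bound combines the second-order cost of randomized rounding~\cite{OKS24,FKO25}, the duality with Lipschitz tests~\cite{BGHN23,GHR24}, and the rounding of fractional solutions~\cite{QZ24}.

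\paragraph{Convex approximation.} The exponent $n/2$ is familiar from the metric entropy of convex functions~\cite{Bro76}. The ``patches'' in our proof are versions of Macbeath regions, and Lemmas~\ref{lem:shape} and~\ref{lem:disjoint} adapt the classical containment property of such regions~\cite{ELR70}. Counting regions by pairing them with their polars is an idea from polytope approximation~\cite{AAFM19,AFM23}. These works concern one fixed body. Our task is to bound the total number of regions used while the function evolves at random.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} collects standard tools, Section~\ref{sec:overview} outlines the arguments, and Section~\ref{sec:discussion} states what remains open. Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main} from Theorem~\ref{thm:jump}, which is proved in Section~\ref{sec:jump}. Section~\ref{sec:dist} proves Theorem~\ref{thm:dist}.

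\section{Preliminaries}\label{sec:prelim}

\subsection{Revealing the Conditional Mean}
Let $\Gamma_k\coloneqq\{z\in\Delta:kz\in\mathbb Z^K\}$. Every point of $\Delta$ is within $\ell_1$ distance $K/k$ of $\Gamma_k$. For a fixed randomized adversary, let $p_t$ be the conditional mean of $y_t$ given the past and the current hint. Following Hart~\cite{Har25}, we may let the forecaster see $p_t$.

\begin{lemma}\label{lem:minimax}
Fix a finite set $\Gamma\subset\Delta$. Suppose that, against each adversary, some forecaster that sees $p_t$ and predicts in $\Gamma$ achieves $\E[\Err+\sum_t|p_t-q_t|^2]\le R$. Then $V^{\Err}_K(T)\le R+O_K(\sqrt T)$.
\end{lemma}

\begin{proof}
Rounding the hints to $\Gamma_T$ changes $\Reg$ by $O(K)$. With hints in $\Gamma_T$ and forecasts in $\Gamma$, the game is finite. By the minimax theorem, it suffices to respond to a fixed randomized adversary, for which $p_t$ is a function of what the forecaster has seen. Finally, $\Reg$ equals $\sum_t(|p_t-q_t|^2-|p_t-h_t|^2)$ plus a martingale with bounded increments. Hence $\E\max\{\Reg,0\}\le\E\sum_t|p_t-q_t|^2+O(\sqrt T)$.
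\end{proof}

\subsection{Tools from Convexity and Analysis}
Let $\omega_n$ be the volume of the Euclidean unit ball, and let $B^\circ\coloneqq\{g:\ip gx\le1\text{ for all }x\in B\}$. A \emph{tangent plane} of a convex function at $x$ is an affine minorant that agrees with it at $x$. The following four theorems can be found in~\cite{AGM15}.

\begin{fact}\label{fact:geometry}
There is an absolute constant $C_0\ge 1$ such that the following hold for every symmetric convex body $B\subset\R^n$ and every compact convex set $G\subset\R^n$.
\begin{enumerate}
\item[(a)] \emph{(John)} Some symmetric ellipsoid $E$ satisfies $E\subseteq B\subseteq\sqrt nE$.
\item[(b)] \emph{(Milman)} Some symmetric ellipsoid $E$ satisfies $\vol E=\vol B$ and $\vol(B\cap E)\ge C_0^{-n}\vol B$.
\item[(c)] \emph{(Bourgain--Milman, Santal\'o)} $C_0^{-n}\omega_n^2\le\vol(B)\vol(B^\circ)\le\omega_n^2$.
\item[(d)] \emph{(Rogers--Shephard)} $\vol(G-G)\le4^n\vol G$.
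\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Chapter XI]{HL93}}]\label{fact:subgradient}
Let $w$ be continuous and convex on a convex body $D$, let $y$ be an interior point, and let $\eta>0$. The set of \emph{$\eta$-subgradients}
$G=\{g:w(z)\ge w(y)+\ip g{z-y}-\eta\text{ for all }z\in D\}$
is compact and convex, and
\[
\max_{g\in G}\ip gv=\inf_{\lambda>0:\ y+\lambda v\in D}\frac{w(y+\lambda v)-w(y)+\eta}{\lambda}.
\]
\end{fact}

We also use Hilbert's inequality~\cite{HLP52}. The vector form follows from the scalar one by Cauchy--Schwarz over the coordinates.

\begin{fact}\label{fact:hilbert}
For finite sequences $(Y_i)$ and $(X_k)$ in a Euclidean space,
\[
\sum_{i\ne k}\frac{\ip{Y_i}{X_k}}{k-i}\le\pi\Big(\sum_i|Y_i|^2\Big)^{1/2}\Big(\sum_k|X_k|^2\Big)^{1/2}.
\]
\end{fact}

\section{Technical Overview}\label{sec:overview}

\subsection{Cancellation via Duality}
By Lemma~\ref{lem:minimax}, the forecaster faces an online clustering problem. It must assign the means $p_t$ to a small number of centers so that each cluster averages to its center. A net achieves this by placing every point close to its center. We only require the errors within a cluster to cancel.

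Our centers are a sparse random sample of the past points. To control the regret as well, we cluster the lifted points $a_t=(p_t,|p_t|^2)$. If a lifted cluster averages to its center, then the original cluster has small variance.

In the dual of the clustering problem, each center $a_i$ has a test vector. Its conditional expectation $f_{i,t}$ is a martingale, and assigning $a_t$ to $a_i$ costs $\ip{f_{i,t}}{a_t-a_i}$. The cheapest assignment therefore costs $-u_t(a_t)$, where
\[
u_t(x)=\max_i\,\ip{f_{i,t}}{a_i-x}.
\]
This is a convex submartingale. If round $t$ costs at least $\eps$ and $a_t$ is then sampled as a center, the value at $a_t$ jumps from at most $-\eps$ to at least $0$. Thus Theorem~\ref{thm:jump} bounds the number of costly rounds.

\subsection{Counting Jumps}
\paragraph{The deterministic case.} Suppose that $u_t$ is a deterministic increasing sequence. Put $w_t=u_t+|\cdot|^2$ and $m_t(g)=\min_x(w_t(x)-\ip gx)$. A jump of size $\eps$ raises $m_t(g)$ by $\Omega(\eps)$ for all $g$ in a ball of radius $\Omega(\sqrt\eps)$. For each $g$, this can happen $O(1/\eps)$ times. Integrating over $g$ gives $O_n(\eps^{-n/2-1})$ jumps.

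\paragraph{Oscillations of the minimum.} For a random process, $m_t(g)$ need not be a submartingale, since the minimizer may move unpredictably. We show that it still makes at most $\exp(O(\sqrt n/\delta))$ jumps of size $\delta$ in expectation. This is far too weak at $\delta=\eps$, but it is $2^{O(n)}$ at the coarse scale $\delta=n^{-1/2}$.

\paragraph{Recursion over scales.} We cover the domain by patches on which $w_t$ is within $\delta$ of an affine function, and discard a patch when the function on it has moved by $\Omega(\delta)$. The bound on the minimum shows that only $2^{O(n)}\delta^{-n/2}$ patches are ever used. After rescaling, each patch is a copy of the original problem with $\eps$ replaced by $\eps/(2\delta)$. Each level of the recursion thus gains a factor of $\sqrt n/2$ in accuracy and costs a factor of $2^{O(n)}n^{n/4}$, which gives the exponent $n/2+O(n/\log n)$.

\section{Discussion}\label{sec:discussion}

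\paragraph{Few outcomes.} The $O(K/\log K)$ term comes from losing $2^{O(n)}$ at every scale. We do not know whether $J_n(\eps)=O_n(\eps^{-n/2-O(1)})$. A bound of this form with a small constant would improve the classical rate for moderate $K$.

\paragraph{Calibration without hints.} Our lower bound uses the regret requirement. Without it, the forecaster may merge distant means, and the leading constant could be smaller than $1/2$. Theorem~\ref{thm:main} shows that it is at most $1/2$.

\paragraph{An efficient forecaster?} Our forecasters are obtained from the minimax theorem. It remains open to achieve the rate of Theorem~\ref{thm:main} in time polynomial in $T$ for fixed $K$.

\section{Calibration from the Jump Inequality}\label{sec:reduction}

\subsection{An Online Assignment Game}
Fix a finite set $A\subset[0,1]^n$ and $\rho\in(0,1]$. Let $\xi_1=1$, and let $\xi_2,\xi_3,\dots$ be independent Bernoulli variables with mean $\rho$. The set of \emph{centers} at time $t$ is $I_t\coloneqq\{i<t:\xi_i=1\}$.

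In round $t$, an opponent picks $a_t\in A$ using $\xi_1,\dots,\xi_{t-1}$ and independent private randomness. If $t\ge2$, the player then picks a distribution $\pi_t$ on $I_t$ as a function of $a_1,\dots,a_t,\xi_1,\dots,\xi_{t-1}$. We let $\pi_1$ be the point mass at $1$. The player's loss is
\[
\Bias\coloneqq\sum_i\Big\|\sum_{t=1}^T\pi_t(i)(a_t-a_i)\Big\|_1 .
\]

\begin{lemma}\label{lem:assignment}
For every $\eps>0$, the player has a strategy that guarantees, against every opponent,
\[
\E\Bias\le\eps T+n+\frac n\rho\,J_n\Big(\frac\eps{5n}\Big).
\]
\end{lemma}

\begin{proof}
The player's strategies form a product of simplices, on which $\E\Bias$ is convex and continuous. There are finitely many deterministic opponents. By the minimax theorem, we may fix a distribution over them. Let $\F_t$ be generated by $a_1,\dots,a_t,\xi_1,\dots,\xi_{t-1}$. This is a finite filtration, and $\xi_t$ is independent of $\F_t$.

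\paragraph{The dual problem.} We have
\[
\E\Bias=\max_f\ \E\sum_{t=2}^T\sum_{i\in I_t}\pi_t(i)\ip{f_i}{a_t-a_i},
\]
where each $f_i$ ranges over the $\F_T$-measurable vectors in $[-1,1]^n$. The objective is bilinear in $(\pi,f)$, so a second application of the minimax theorem lets us fix $f$. Put $f_{i,t}\coloneqq\E[f_i\mid\F_t]$. Since $\pi_t$ is $\F_t$-measurable, the best response to $f$ has value $\E\sum_{t=2}^Tc_t$, where
\[
c_t\coloneqq\min_{i\in I_t}\ip{f_{i,t}}{a_t-a_i}\le n .
\]

\paragraph{Costly rounds cause jumps.} For $t\ge2$, define $u_t(x)\coloneqq\max_{i\in I_t}\ip{f_{i,t}}{a_i-x}$. Since $I_t\subseteq I_{t+1}$, for each $i\in I_t$ we have $\E[u_{t+1}(x)\mid\F_t]\ge\ip{f_{i,t}}{a_i-x}$. Hence $u$ is a convex submartingale. With $B=[-1,1]^n$, it satisfies $\|u_t\|_{4B}\le5n$.

We have $u_t(a_t)=-c_t$, and $u_{t+1}(a_t)\ge0$ whenever $\xi_t=1$. Therefore,
\[
\rho\sum_{t=2}^{T-1}\Pr[c_t\ge\eps]=\sum_{t=2}^{T-1}\Pr[c_t\ge\eps,\ \xi_t=1]\le\E N_\eps(u;B)\le J_n\Big(\frac\eps{5n}\Big).
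\]
The lemma follows from $c_t\le\eps+n\one{c_t\ge\eps}$ for $t<T$ and $c_T\le n$.
\end{proof}

\subsection{The Forecaster}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=K+1$, $\gamma_K=\alpha_n+3$, $\eps=T^{-1/\gamma_K}$, and $\rho=\eps^2$. We apply Lemma~\ref{lem:minimax} with $\Gamma=\Gamma_T$.

Given $p_t$, the forecaster rounds it to $\bar p_t\in\Gamma_T$ with $\|p_t-\bar p_t\|_1\le K/T$. It passes $a_t=(\bar p_t,|\bar p_t|^2)$ to the strategy from Lemma~\ref{lem:assignment}, draws $i_t\sim\pi_t$, and predicts $q_t=\bar p_{i_t}$. Once all randomness other than the $\xi_i$ is fixed, $a_t$ is a function of $\xi_1,\dots,\xi_{t-1}$. Thus the points come from a valid opponent, and Theorem~\ref{thm:jump} gives
\[
\E\Bias=O_K(\eps T+\eps^{-2-\alpha_n})=O_K(\eps T).
\]

\paragraph{Calibration error.} Let
\[
Z_i\coloneqq\sum_t\big(\one{i_t=i}(y_t-\bar p_i)-\pi_t(i)(p_t-\bar p_i)\big).
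\]
By the triangle inequality, $\ECE\le\Bias+K+\sum_i\|Z_i\|_1$. Each $Z_i$ is a sum of martingale differences, so $\sum_i\E|Z_i|^2\le\sum_t\E|y_t-q_t|^2\le2T$. Moreover, $Z_i=0$ unless $\xi_i=1$. By Cauchy--Schwarz,
\[
\E\sum_i\|Z_i\|_1\le\sqrt{K(1+\rho T)\cdot2T}=O_K(\eps T).
\]

\paragraph{Regret.} The identity $|\bar p_t-\bar p_i|^2=\ip{(-2\bar p_i,1)}{a_t-a_i}$ gives
\[
\sum_t\sum_i\pi_t(i)|\bar p_t-\bar p_i|^2\le2\Bias .
\]
Hence $\E\sum_t|p_t-q_t|^2\le2\E\Bias+O(K)=O_K(\eps T)$. Since $\sqrt T\le\eps T$, Lemma~\ref{lem:minimax} completes the proof.
\end{proof}

\section{Jumps of Convex Submartingales}\label{sec:jump}
In this section, $C$ denotes an absolute constant whose value may change from line to line.

\subsection{Oscillations of the Minimum}
We first control a single real statistic of the process. The proof pairs harmonic weights with Hilbert's inequality. This device is classical in the study of triangular truncation~\cite{KP70}, and harmonic weights were recently used for calibration in~\cite{FM26}.

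\begin{lemma}\label{lem:minimum}
Let $B\subset\R^n$ be a symmetric convex body, let $v$ be a $[-1,1]$-valued convex submartingale on $4B$, and let $m_t\coloneqq\min_{3B}v_t$. Then $\E N_\eta(m)\le\exp(C\sqrt n/\eta)$ for all $\eta\in(0,1]$.
\end{lemma}

\begin{proof}
Write $D=3B$. If $g$ is a subgradient of $v_t$ at $z\in D$, then $\ip gb\le v_t(z+b)-v_t(z)\le2$ for all $b\in B$. So every tangent plane $\ell$ at a point of $D$ satisfies $\|\ell\|_D\le13$.

\paragraph{Martingale minorants.} We claim that, for each time $s$, there is a martingale $(M_t)_{t\ge s}$ of affine functions with
\begin{equation}\label{eq:minorant}
M_s\equiv m_s,\qquad M_t\le v_t\text{ on }D,\qquad\E\big[\|M_T\|_D^2\mid\F_s\big]\le C .
\end{equation}
Start from $\ell_s\equiv m_s$. Given an affine $\ell_t\le v_t$ on $D$, let $\bar v=\E[v_{t+1}\mid\F_t]$, and let $z$ minimize the nonnegative function $\bar v-\ell_t$ on $D$. By first-order optimality, $\bar v$ has a tangent plane at $z$ that is at least $\ell_t$ on $D$. Since $z$ is interior to $4B$, the sum rule for subgradients expresses this plane as $\E[\ell_{t+1}\mid\F_t]$, where $\ell_{t+1}$ is a tangent plane of $v_{t+1}$ at $z$.

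Thus $d_t\coloneqq\E[\ell_{t+1}\mid\F_t]-\ell_t$ is nonnegative on $D$. Put $A_t=\sum_{s\le r<t}d_r$ and $M_t=\ell_t-A_t$. This is a martingale with the first two properties. For the third, note that $\E[A_T(0)-A_r(0)\mid\F_r]=\E[\ell_T(0)-\ell_r(0)\mid\F_r]\le26$, so
\[
\E[A_T(0)^2\mid\F_s]\le2\E\Big[\sum_{s\le r<T}d_r(0)\big(A_T(0)-A_r(0)\big)\Bigm|\F_s\Big]\le2\cdot26^2 .
\]
Since $A_T$ is affine and nonnegative on the symmetric body $D$, we have $\|A_T\|_D\le2A_T(0)$. This proves~\eqref{eq:minorant}.

\paragraph{Crossings of one interval.} Fix an interval $[a,a+\eta/2]$. Let $\sigma_1<\tau_1<\sigma_2<\cdots$ be the successive times at which $m_t\le a$ and $m_t\ge a+\eta/2$, alternately. Let $L$ be the number of finite $\sigma_k$.

By Fact~\ref{fact:geometry}(a), we may choose coordinates in which $D$ contains the unit ball and lies in the ball of radius $\sqrt n$. Identify an affine function $\ell=c+\ip g\cdot$ with $(c,g)\in\R^{n+1}$, so that $|(c,g)|\le\|\ell\|_D$. Let $x_k$ minimize $v_{\sigma_k}$ on $D$, and let $M^{(i)}$ be the martingale from~\eqref{eq:minorant} started at $\tau_i$. Define
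\[
X_k\coloneqq(1,x_k),\qquad Y_i\coloneqq m_{\tau_i}-M^{(i)}_T,
\]
where each vector is set to $0$ if the corresponding time is infinite. Then $\E\sum_k|X_k|^2\le(n+1)\E L$ and $\E\sum_i|Y_i|^2\le C\E L$.

If $k\le i$, conditioning on $\F_{\tau_i}$ gives $\E\ip{Y_i}{X_k}=0$. If $k>i$, conditioning on $\F_{\sigma_k}$ gives
\[
\E\ip{Y_i}{X_k}=\E\Big[\one{\sigma_k<\infty}\big(m_{\tau_i}-M^{(i)}_{\sigma_k}(x_k)\big)\Big]\ge\frac\eta2\Pr[L\ge k],
\]
because $M^{(i)}_{\sigma_k}(x_k)\le m_{\sigma_k}\le a$. Fact~\ref{fact:hilbert} and Cauchy--Schwarz now yield
\[
\frac\eta2\,\E\sum_{1\le i<k\le L}\frac1{k-i}\le\E\sum_{i\ne k}\frac{\ip{Y_i}{X_k}}{k-i}\le C\sqrt n\,\E L .
\]
The sum on the left is at least $L\ln L-L$. By Jensen's inequality, $\E L\le\exp(1+C\sqrt n/\eta)$.

\paragraph{From crossings to jumps.} Each jump of size $\eta$ crosses one of the at most $4/\eta$ intervals $[j\eta/2,(j+1)\eta/2]\subseteq[-1,1]$ with $j\in\mathbb Z$. Each interval is crossed at most $2L+1$ times, for its own value of $L$. Summing over the intervals proves the lemma.
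\end{proof}

\subsection{Two Normalizations}
Call a symmetric convex body $B$ \emph{regular} if it lies in the unit ball and $\vol B\ge(2C_0)^{-n}\omega_n$. By Fact~\ref{fact:geometry}(c), a regular body satisfies $\vol B^\circ\le C^n\omega_n$. The next lemma, proved in Appendix~\ref{app:normalize}, lets us assume that the body is regular and that the process moves in small steps.

\begin{lemma}\label{lem:normalize}
Fix $\eps,\eta>0$. Suppose that $\E N_\eps(u;B)\le R$ whenever $B\subset\R^n$ is regular and $u$ is a $[-1,1]$-valued convex submartingale on $4B$ with $\|u_{t+1}-u_t\|_{4B}\le\eta$ for all $t$. Then $J_n(\eps)\le C^nR$.
\end{lemma}

In the next two subsections, we fix $\delta\in(0,1]$, a regular body $B$, and such a process $u$ with steps of size at most $\delta/64$. We work with $w_t(x)\coloneqq u_t(x)+|x|^2$, which has the same increments as $u_t$.

\subsection{Covering by Patches}
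For a convex function $w$, consider the second difference
\[
\D w(x;v)\coloneqq w(x+v)+w(x-v)-2w(x).
\]
It is even and convex in $v$ and vanishes at $0$, so $\D w(x;\theta v)\le\theta\,\D w(x;v)$ for $\theta\in[0,1]$.

\begin{definition}[Patch]
A patch opened at time $\sigma$ with center $x\in B$ has \emph{shape}
\[
S\coloneqq\{v\in B:\D w_\sigma(x;v)\le\delta\}
\]
and \emph{core} $x+S/100$. It \emph{expires} at the first time $\tau>\sigma$ with $\|w_\tau-w_\sigma\|_{x+S}>\delta/16$, where $\tau=\infty$ if there is no such time. It is \emph{active} at the times $t\le T$ with $\sigma\le t<\tau$.
\end{definition}

The shape is a symmetric convex body. For $v\in B$ we have $2|v|^2\le\D w_\sigma(x;v)\le6$. Hence $S$ contains $(\delta/6)B$ and lies in the ball of radius $\sqrt{\delta/2}$. If $\ell$ is a tangent plane of $w_\sigma$ at $x$, then
\begin{equation}\label{eq:flat}
0\le w_\sigma-\ell\le\delta\quad\text{on }x+S .
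\end{equation}
Because the steps are small, we also have
\begin{equation}\label{eq:stable}
\|w_t-w_\sigma\|_{x+S}\le\delta/8\quad\text{for }\sigma\le t\le\min\{\tau,T\}.
\end{equation}

We open patches greedily. At each time $t=0,\dots,T$, as long as some point of $B$ is not covered by the sets $x+S/4$ of the active patches, we open a patch at such a point. These choices are made separately on each atom of $\F_t$, so the construction is adapted.

The following lemma says that $w_t$ cannot be much flatter anywhere on a patch than $w_\sigma$ was at the center.

\begin{lemma}\label{lem:shape}
Consider a patch $(x,S,\sigma,\tau)$, a time $\sigma\le t\le\min\{\tau,T\}$, and a point $y\in x+S$. If $y\pm v\in3B$ and $\D w_t(y;v)\le2\delta$, then $v\in12S$.
\end{lemma}

\begin{proof}
By~\eqref{eq:stable}, the functions $\D w_t(x;\cdot)$ and $\D w_\sigma(x;\cdot)$ differ by at most $\delta/2$ on $S$. Write $y=x+a$ with $a\in S$. The point $x\pm v/2$ is the midpoint of $y\pm v$ and $x-a$, so convexity gives
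\[
\D w_t(x;v/2)\le\tfrac12\D w_t(y;v)+\D w_t(x;a)\le\delta+\tfrac32\delta .
\]
Therefore $\D w_t(x;\theta v/12)\le5\delta/12$ for all $\theta\in[0,1]$.

Since $y\pm v\in3B$, we have $v\in3B$ and thus $v/12\in B$. If $v/12\notin S$, then by continuity some $\theta\in(0,1)$ satisfies $\D w_\sigma(x;\theta v/12)=\delta$. The vector $\theta v/12$ then lies in $S$, so $\D w_t(x;\theta v/12)\ge\delta/2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Patches that are active at the same time have disjoint cores.
\end{lemma}

\begin{proof}
Suppose that $(x_2,S_2)$ is opened at time $t$ while $(x_1,S_1)$ is active, and that $y$ lies in both cores. For $v\in S_2/2$, the points $y$ and $y\pm v$ lie in $x_2+S_2$, so~\eqref{eq:flat} gives $\D w_t(y;v)\le2\delta$. Lemma~\ref{lem:shape}, applied to the first patch, yields $S_2\subseteq24S_1$. Hence $x_2-x_1\in S_1/100+24S_1/100=S_1/4$. This means that $x_2$ was already covered, a contradiction.
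\end{proof}

All cores lie in $2B$ and contain a translate of $(\delta/600)B$. So Lemma~\ref{lem:disjoint} also shows that the greedy procedure terminates at each time.

\subsection{Counting the Patches}
We charge each patch to a set of slopes. A patch with a small core receives a correspondingly large set.

\begin{lemma}\label{lem:slopes}
Consider a patch $(x,S,\sigma,\tau)$, a time $\sigma\le t\le\min\{\tau,T\}$, and a point $y\in x+S$. Let $G$ be the set of $(\delta/32)$-subgradients at $y$ of $w_t$ restricted to $3B$. Then $G\subseteq12B^\circ$ and
\[
\vol(G)\cdot\vol(S/100)\ge(\delta/C)^n\omega_n^2 .
\]
\end{lemma}

\begin{proof}
For $g\in G$ and $b\in B$, we have $y+b\in3B$, so $\ip gb\le w_t(y+b)-w_t(y)+\delta/32\le12$. This proves the inclusion.

Fix $v\notin12S$. By Fact~\ref{fact:subgradient}, $\max_{g\in G-G}\ip gv$ is the infimum of
\[
\left[\frac{w_t(y+\lambda v)-w_t(y)}\lambda+\frac{w_t(y-\mu v)-w_t(y)}\mu\right]+\frac\delta{32}\Big(\frac1\lambda+\frac1\mu\Big)
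\]
over $\lambda,\mu>0$ with $y+\lambda v,\,y-\mu v\in3B$. The bracket is nonnegative by convexity. If $\min\{\lambda,\mu\}\le1$, the last term is at least $\delta/32$. Otherwise $y\pm v\in3B$, and by monotonicity of difference quotients the bracket is at least $\D w_t(y;v)$. This exceeds $2\delta$ by Lemma~\ref{lem:shape}.

The support function of $G-G$ is therefore at least $\delta/32$ outside $12S$, which means that $G-G\supseteq(\delta/384)S^\circ$. Parts (c) and (d) of Fact~\ref{fact:geometry} give the volume bound.
\end{proof}

\begin{lemma}\label{lem:count}
The expected total number of patches is at most $C^n\delta^{-n/2}\exp(C\sqrt n/\delta)$.
\end{lemma}

\begin{proof}
For $g\in12B^\circ$, let $m_t(g)$ be the minimum of $w_t-\ip g\cdot$ on $3B$, and let $z_t(g)$ be the minimizer. Since $w_t-|\cdot|^2$ is convex,
\begin{equation}\label{eq:strong}
w_t(y)-\ip gy\ge m_t(g)+|y-z_t(g)|^2\quad\text{for all }y\in3B .
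\end{equation}

\paragraph{A clock for each slope.} Set $t_0=0$, and let $t_{j+1}$ be the first time after $t_j$ at which $m_t(g)$ differs from $m_{t_j}(g)$ by at least $\delta/64$. We call $t_1,t_2,\dots$ the \emph{ticks} of $g$. Within a stretch $[t_j,t_{j+1})$, any two values of $m_t(g)$ differ by less than $\delta/32$.

The \emph{checkpoints} of $g$ are the time $T$ and the times $t_j-1$ for $j\ge1$. Let $Q(g)$ be their number. The process $w_t-\ip g\cdot$ is a convex submartingale bounded by $65$ on $4B$, so Lemma~\ref{lem:minimum} gives
\begin{equation}\label{eq:checkpoints}
\E Q(g)\le\exp(C\sqrt n/\delta).
\end{equation}

\paragraph{Charging a patch.} For each patch $(x,S,\sigma,\tau)$ we choose a time $r$ and a point $y\in x+S$, as follows. If the patch never expires, take $r=T$ and $y=x$. Otherwise, take $y$ with $|w_\tau(y)-w_\sigma(y)|>\delta/16$, and let $r\in\{\sigma,\tau\}$ be the time at which the value at $y$ is larger. Let $G$ be the set from Lemma~\ref{lem:slopes} for this time and point. By definition,
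\begin{equation}\label{eq:nearmin}
w_r(y)-\ip gy\le m_r(g)+\delta/32\quad\text{for all }g\in G .
\end{equation}

We claim that every $g\in G$ has a checkpoint $s$ at which the patch is active and
\begin{equation}\label{eq:closemin}
|m_s(g)-m_r(g)|\le\delta/32 .
\end{equation}
If the patch never expires, take $s=T$. Otherwise, let $r'$ be the other element of $\{\sigma,\tau\}$. By~\eqref{eq:nearmin},
\[
m_r(g)>w_{r'}(y)-\ip gy+\delta/32\ge m_{r'}(g)+\delta/32,
\]
so $g$ has a tick in $(\sigma,\tau]$. There are two cases.
\begin{itemize}
\item If $r=\sigma$, let $t$ be the first such tick and put $s=t-1$. Then $s$ and $r$ lie in the same stretch.
\item If $r=\tau$, let $t$ be the last such tick and put $s=t-1$. Then $|m_r(g)-m_t(g)|<\delta/64$, while $|m_t(g)-m_s(g)|\le\delta/64$ because the steps are small.
\end{itemize}
In both cases $\sigma\le s<\tau$ and~\eqref{eq:closemin} holds, which proves the claim.

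By~\eqref{eq:stable}, $|w_s(y)-w_r(y)|\le\delta/4$. Together with~\eqref{eq:nearmin} and~\eqref{eq:closemin}, this gives $w_s(y)-\ip gy\le m_s(g)+\delta$. Hence $|y-z_s(g)|\le\sqrt\delta$ by~\eqref{eq:strong}. Every point of the core is within $1.01\sqrt{\delta/2}$ of $y$. So the core lies in the ball of radius $2\sqrt\delta$ around $z_s(g)$.

\paragraph{Double counting.} Fix $g$, and group the patches with $g\in G$ by the checkpoint found above. The patches in one group are active at the same time. By Lemma~\ref{lem:disjoint}, their cores are disjoint subsets of one ball of radius $2\sqrt\delta$. Integrating over $g$ gives
\[
\sum_{\text{patches}}\vol(G)\cdot\vol(S/100)\le(2\sqrt\delta)^n\omega_n\int_{12B^\circ}Q(g)\,dg .
\]
Each term on the left is at least $(\delta/C)^n\omega_n^2$ by Lemma~\ref{lem:slopes}. The lemma follows by taking expectations and using~\eqref{eq:checkpoints} and $\vol(12B^\circ)\le C^n\omega_n$.
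\end{proof}

\subsection{Completing the Recursion}
\begin{proof}[Proof of Theorem~\ref{thm:jump}]
Adding dummy coordinates shows that $J_n$ is nondecreasing in $n$, so we may assume $n\ge16$. Take $\delta=n^{-1/2}$, and let $B$ and $u$ be as above. By Lemma~\ref{lem:count}, the expected number of patches is at most $C^nn^{n/4}$.

For a patch $(x,S,\sigma,\tau)$, let $\ell$ be a tangent plane of $w_\sigma$ at $x$, and define
\[
u'_t(v)\coloneqq\frac{(w_{\min\{t,\tau\}}-\ell)(x+v)}{2\delta}\qquad(v\in S,\ \sigma\le t\le T).
\]
Condition on the atom of $\F_\sigma$ on which the patch is opened. Since $\tau$ is a stopping time, $u'$ is a convex submartingale on $S$. It is $[-1,1]$-valued by~\eqref{eq:flat} and~\eqref{eq:stable}. So the conditional expectation of $N_{\eps/(2\delta)}(u';S/4)$ is at most $J_n(\eps/(2\delta))$.

Now consider the intervals $[s_i,t_i]$ that realize $N_\eps(u;B)$. For each of them, choose $y_i\in B$ with $|u_{t_i}(y_i)-u_{s_i}(y_i)|\ge\eps$, and assign the interval to a patch that is active at time $s_i$ and has $y_i\in x+S/4$. If $t_i\le\tau$, the interval is a jump of size $\eps/(2\delta)$ for $u'$ on $S/4$. Otherwise $s_i<\tau<t_i$, which happens for at most one interval per patch. Therefore,
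\[
\E N_\eps(u;B)\le C^nn^{n/4}\big(1+J_n(\eps\sqrt n/2)\big).
\]

By Lemma~\ref{lem:normalize}, there is $\Lambda=C^nn^{n/4}$ such that
\[
1+J_n(\eps)\le\Lambda\big(1+J_n(\eps\sqrt n/2)\big)\quad\text{for all }\eps>0 .
\]
Since $J_n(\eps)=0$ for $\eps>2$ and $\sqrt n/2\ge2$, the recursion ends after at most $2+\log(1/\eps)/\log(\sqrt n/2)$ steps. Hence $J_n(\eps)\le\Lambda^2\eps^{-\alpha_n}$, where
\[
\alpha_n=\frac{\log\Lambda}{\log(\sqrt n/2)}=\frac{\frac n4\log n+O(n)}{\frac12\log n-\log2}=\frac n2+O\Big(\frac n{\log n}\Big).\qedhere
\]
\end{proof}

\section{Recalibration under the Distance from Calibration}\label{sec:dist}
Throughout this section, $d=K-1$, so the rate in Theorem~\ref{thm:dist} is $T^{d/(d+2)}$.

\subsection{The Lower Bound}
The adversary reveals the true distribution as the hint. Low regret then keeps the forecasts near the hints, where the noise can be detected by a Lipschitz test.

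\begin{proof}[Proof of Theorem~\ref{thm:dist}, the first part]
Let $k=\lfloor T^{1/(d+2)}\rfloor$ and $r=1/(8Kk)$. Let $H$ consist of the $M=k^d$ points of $\Delta$ whose first $d$ coordinates lie in $\{j/(4Kk):k<j\le2k\}$. These points are $2r$-separated. The adversary cycles through $H$ as its hints and draws each $y_t$ independently with mean $h_t$. Each hint is used at least $k^2$ times, and
\[
R\coloneqq\E\Reg=\E\sum_t|q_t-h_t|^2 .
\]

For $c\in H$, let $b_c(q)=\max\{r-|q-c|,0\}$. At most one $b_c$ is nonzero at any point. For any choice of signs, $\phi=\sum_c\pm b_c$ is $1$-Lipschitz and bounded by $1$. Hence $q\mapsto\phi(q)(y_t-q)_1$ is $2$-Lipschitz, where $(\cdot)_1$ denotes the first coordinate. Also, $\sum_t\phi(q'_t)(y_t-q'_t)_1=0$ whenever $\ECE(q')=0$. Optimizing the signs gives
\[
2\CalDist\ge\sum_{c\in H}\Big|\sum_tb_c(q_t)(y_t-q_t)_1\Big| .
\]
We split each summand as
\[
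b_c(h_t)(y_t-h_t)_1+\big(b_c(q_t)-b_c(h_t)\big)(y_t-h_t)_1+b_c(q_t)(h_t-q_t)_1,
\]
and estimate $\E\sum_c|\sum_t(\cdot)|$ for each of the three terms.
\begin{itemize}
\item The first term sums to $r$ times a centered binomial with at least $k^2$ trials and success probability in $[1/(4K),1/(2K)]$. It contributes $\Omega_K(Mrk)=\Omega_K(M)$.
\item The second term is a martingale difference, and $\sum_c(b_c(q_t)-b_c(h_t))^2\le2|q_t-h_t|^2$. By Cauchy--Schwarz, it contributes at most $\sqrt{2MR}$.
\item The third term contributes at most $r\E\sum_t|q_t-h_t|\le r\sqrt{TR}=O_K(\sqrt{MR})$.
\end{itemize}
Thus $\E\CalDist\ge\Omega_K(M)-O_K(\sqrt{MR})$. It follows that either $\E\CalDist$ or $R$ is $\Omega_K(M)=\Omega_K(T^{d/(d+2)})$.
\end{proof}

\subsection{The Upper Bound}
Let $\mathcal L$ be the family of maps $\beta:\Delta\to[-2,2]^K$ whose coordinates are $1$-Lipschitz with respect to $\|\cdot\|_1$.

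\begin{lemma}\label{lem:duality}
If all forecasts lie in $\Gamma_k$, then $\CalDist\le\sup_{\beta\in\mathcal L}\sum_t\ip{\beta(q_t)}{y_t-q_t}+2K|\Gamma_k|$.
\end{lemma}

\begin{proof}
Consider the linear program that minimizes $\sum_{t,z}x_{t,z}\|q_t-z\|_1$ over $x\ge0$, subject to $\sum_{z\in\Gamma_k}x_{t,z}=1$ for each $t$ and $\sum_tx_{t,z}(y_t-z)=0$ for each $z\in\Gamma_k$. It is feasible, since round $t$ can be sent to $z=y_t$. Let $W$ be its value.

\paragraph{Rounding.} Fix an optimal solution. Replace the second family of constraints by requiring each sum $\sum_{t:y_t=e_j}x_{t,z}$ to lie between the floor and the ceiling of its current value. This is a flow problem with integer capacities, so it has an integral solution of cost at most $W$. That solution defines forecasts $q'$ with $\ECE(q')\le2K|\Gamma_k|$. Hence $\CalDist(q)\le W+\CalDist(q')\le W+2K|\Gamma_k|$.

\paragraph{Duality.} By linear programming duality, there are vectors $\lambda_z$ such that $W=\sum_t\ip{\beta(q_t)}{y_t}$, where
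\[
\beta_j(p)\coloneqq\min_{z\in\Gamma_k}\big(\|p-z\|_1+\ip{\lambda_z}{e_j-z}\big).
\]
Each $\beta_j$ is $1$-Lipschitz, and $\ip{\beta(z)}z\le0$ for all $z\in\Gamma_k$. Taking $z=e_j$ shows that $\beta_j\le2$ everywhere. So the map $\beta'$ with coordinates $\beta'_j\coloneqq\max\{\beta_j,-2\}$ lies in $\mathcal L$.

We check that $\ip{\beta'(z)}z\le0$ still holds on $\Gamma_k$. This is clear unless $\beta_i(z)\ge0$ for some $i$. In that case, let $P=\{j:\beta_j(z)<-2\}$ and $s=\sum_{j\in P}z_j$. Obtain $z'\in\Gamma_k$ from $z$ by moving the mass on $P$ to coordinate $i$. Since $\|z-z'\|_1=2s$,
\[
\ip{\beta'(z)}z\le\ip{\beta(z)}{z'}-2s\le\ip{\beta(z')}{z'}\le0 .
\]
Therefore $W\le\sum_t\ip{\beta'(q_t)}{y_t}\le\sum_t\ip{\beta'(q_t)}{y_t-q_t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}, the second part]
Let $k=2^m$ be within a factor of $2$ of $T^{1/(d+2)}$. We apply Lemma~\ref{lem:minimax} with $\Gamma=\Gamma_k$. The forecaster rounds $p_t$ to a random $q_t\in\Gamma_k$ with mean $p_t$ and $\|q_t-p_t\|_\infty\le1/k$. To do so, it adds one uniform variable in $[0,1)$ to all partial sums of $kp_t$ and rounds them down. This guarantees $\sum_t|p_t-q_t|^2\le KT/k^2$.

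Let $\pi_t$ be the conditional distribution of $q_t$, and put
\[
Z_z\coloneqq\sum_t\big(\one{q_t=z}(y_t-z)-\pi_t(z)(p_t-z)\big).
\]
Because the rounding is unbiased, every $\beta\in\mathcal L$ satisfies
\begin{align*}
\sum_t\ip{\beta(q_t)}{y_t-q_t}
&=\sum_z\ip{\beta(z)}{Z_z}+\sum_{t,z}\pi_t(z)\ip{\beta(z)-\beta(p_t)}{p_t-z}\\
&\le\sum_z\ip{\beta(z)}{Z_z}+K^2T/k^2 .
\end{align*}

For $j=0,\dots,m$, partition $\Gamma_k$ according to $(\lfloor2^jz_1\rfloor,\dots,\lfloor2^jz_d\rfloor)$. These partitions are nested. Level $j$ has $O_K(2^{jd})$ cells of diameter $O_K(2^{-j})$, and level $m$ consists of singletons. Write $Z_Q=\sum_{z\in Q}Z_z$ for a cell $Q$. Choosing a point in each cell and telescoping the values of $\beta$ gives
\[
\sup_{\beta\in\mathcal L}\sum_z\ip{\beta(z)}{Z_z}\le O_K(1)\sum_{j=0}^m2^{-j}\sum_{Q\text{ at level }j}|Z_Q| .
\]
Each $Z_Q$ is a sum of martingale differences, so $\sum_Q\E|Z_Q|^2\le2T$ at every level. Cauchy--Schwarz and Lemma~\ref{lem:duality} yield
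\[
\E\CalDist=O_K\Big(\frac T{k^2}+k^d+\sqrt T\sum_{j=0}^m2^{j(d/2-1)}\Big).
\]
This is $O_K(T^{d/(d+2)})$ for $d\ge3$ and $O(\sqrt T\log T)$ for $d=2$.
\end{proof}

\appendix
\section{Omitted Proof for Section~\ref{sec:jump}}\label{app:normalize}

\begin{proof}[Proof of Lemma~\ref{lem:normalize}]
We remove the two assumptions in turn.

\paragraph{Small steps.} Let $B$ be regular, and let $u$ be any $[-1,1]$-valued convex submartingale on $4B$. We subdivide each step from $u_t$ to $u_{t+1}$. First, move linearly from $u_t$ up to $\E[u_{t+1}\mid\F_t]$ in steps of size at most $\eta$. Then generate the atom of $\F_{t+1}$ through finitely many yes/no questions, taking the current function to be the conditional expectation of $u_{t+1}$.

Each question is resolved gradually. If the current probability of ``yes'' is $p$, move it to $p\pm\min\{\eta/2,p,1-p\}$ with equal probabilities, and repeat until it reaches $\{0,1\}$. This martingale is absorbed almost surely, and it ends at $1$ with probability equal to its initial value. During the walk, the current function is $pu^{\mathrm{yes}}+(1-p)u^{\mathrm{no}}$, where $u^{\mathrm{yes}}$ and $u^{\mathrm{no}}$ are the conditional expectations of $u_{t+1}$ given the two answers. So each move has size at most $\eta$.

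We keep the new process constant once it has generated $u_T$. It almost surely contains a copy of $u$ as a subsequence. For every $m$, its first $m$ steps form a convex submartingale on a finite probability space, which satisfies the hypothesis of the lemma. Letting $m\to\infty$, monotone convergence gives $\E N_\eps(u;B)\le R$.

\paragraph{Regular bodies.} Now let $B$ be any symmetric convex body. Take $E$ from Fact~\ref{fact:geometry}(b), and choose coordinates in which $E$ is the unit ball. Then $B'\coloneqq(B\cap E)/2$ is regular.

Choose a maximal set of points $x_j\in B$ for which the sets $x_j+B'/2$ are disjoint. These sets lie in $5B/4$, so there are at most $(5C_0)^n$ of them. By maximality, the sets $x_j+B'$ cover $B$. Moreover, $x_j+4B'\subseteq3B$, so $u_t(x_j+\cdot)$ is a convex submartingale on $4B'$. Hence
\[
\E N_\eps(u;B)\le\sum_j\E N_\eps(u;x_j+B')\le(5C_0)^nR.\qedhere
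\]
\end{proof}

\end{document}
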